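\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\title{Effective lower bounds for the complexity of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adamczewski and Bugeaud proved that the number $p(n)$ of blocks of length $n$ in the base-$b$ expansion of an algebraic irrational number satisfies $p(n)/n\to\infty$. Their proof is ineffective. First, we make this theorem effective, uniformly in the base and in the height, without using the Subspace Theorem. One combinatorial step uses a tolerance for mismatches like that behind Nguyen's refined Diophantine exponent. Second, we show that $p(n)\gg n\log n/\log\log n$ for infinitely many $n$. This raises the exponent of the logarithm in the Bugeaud--Evertse bound from the recent value $1/2$ to any number below $1$.
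\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\xi\in(0,1)$ is an algebraic number of degree $d\geq2$, $P$ is its minimal polynomial over $\Z$, and $H$ is the largest absolute value of a coefficient of $P$. For an integer $b\geq2$, we write
\[\xi=\sum_{i\geq1}a_ib^{-i},\qquad a_i\in\{0,\ldots,b-1\},\]
and we let $p(n)=p(n,\xi,b)$ be the number of distinct subwords of length $n$ of $\mathbf a=a_1a_2\cdots$. Since Borel \cite{Borel}, one expects that $p(n)=b^n$. The main result in this direction is the theorem of Adamczewski and Bugeaud \cite{AB}:
\begin{equation}\label{eq: AB}
\lim_{n\to\infty}\frac{p(n)}{n}=\infty.
\end{equation}
Its proof rests on the Subspace Theorem, so it gives no bound for the last $n$ with $p(n)\leq Cn$. Quantitative versions of the Subspace Theorem count the exceptional scales but do not locate them. With these versions, Bugeaud \cite{Bugeaud} obtained $p(n)\geq(1+1/M)n$ for all $n$, where $M=M(d,H)$ is explicit and large. To our knowledge, the problem of making \eqref{eq: AB} effective has remained open. Our first main result solves it.

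\begin{theorem}\label{theorem: effective}
There is an algorithm which, given integers $d\geq2$ and $C\geq1$, computes an integer $N=N(d,C)$ with the following property. For every $\xi$ of degree $d$, every $b\geq2$ and every $n\geq1$,
\[b^n\geq(2H)^{N}\quad\Longrightarrow\quad p(n,\xi,b)>Cn.\]
\end{theorem}

The only Diophantine input is that a non-zero integer has absolute value at least $1$. The algorithm is an exhaustive search which we prove to terminate, and we do not obtain a closed formula for $N$. Since $N$ does not depend on $b$, the theorem has content even for $n=1$.

\begin{corollary}
The number of distinct digits in the base-$b$ expansion of $\xi$ tends to infinity with $b$, effectively.
\end{corollary}

Our second aim is to find explicit rates in \eqref{eq: AB}, at the price of discarding some values of $n$. Bugeaud and Evertse \cite{BE} proved that
\begin{equation}\label{eq: BE}
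\limsup_{n\to\infty}\frac{p(n)}{n(\log n)^\eta}=\infty
\end{equation}
for $\eta<1/11$. Stephan recently replaced the exponent $1/11$ by $1/4$ \cite{Stephan1}, and then by $1/2$ \cite{Stephan2}. We reach the exponent $1$.

\begin{theorem}\label{theorem: log}
There is an effectively computable $c=c(d,H)\geq1$ such that, for every $b\geq2$ and every real $C\geq2$,
\[\sum_{n\geq1,\ p(n)\leq Cn}\frac1n\leq c\,C\log C.\]
Consequently,
\[\limsup_{n\to\infty}\frac{p(n)\log\log n}{n\log n}>0,\]
and for every $\eta\in(0,1)$ we have $p(n)>n(\log n)^\eta$ on a set of logarithmic density $1$. In particular, \eqref{eq: BE} holds for all $\eta<1$.
\end{theorem}

The same proof improves the lower bound of order $(\log X)^{3/2}(\log\log X)^{-1/2}$ given in \cite{BE} for the number of digit changes.

\begin{theorem}\label{theorem: changes}
For $X$ large enough, the number of $i<X$ with $a_i\neq a_{i+1}$ is at least $(\log X)^2/(1000\,c\log\log X)$.
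\end{theorem}

Table~\ref{table} compares the bounds for $p(n)$. All of them remain very far from Borel's prediction.

\begin{table}[htpb]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Source}&\textbf{Lower bound for $p(n)/n$}&\textbf{Range}\\\hline
\cite{AB}&any constant&large $n$, ineffective\\\hline
\cite{Bugeaud}&$1+1/M$&all $n$\\\hline
Theorem~\ref{theorem: effective}&any constant&large $b^n$, effective\\\hline
\cite{BE}&$(\log n)^\eta$, $\eta<1/11$&infinitely many $n$\\\hline
\cite{Stephan2}&$(\log n)^\eta$, $\eta<1/2$&infinitely many $n$\\\hline
Theorem~\ref{theorem: log}&$\gg\log n/\log\log n$&infinitely many $n$\\\hline
\end{tabular}
\vspace{0.2cm}
\caption{Lower bounds for the complexity of $\xi$}
\label{table}
\end{table}

\subsection{Mismatches}
The proof of \eqref{eq: AB} extracts one short exact repetition from a word of low complexity. Nguyen's refined Diophantine exponent $\mathbf{Rdio}$ \cite{Nguyen1,Nguyen2}, which builds on the stuttering and echoing words of \cite{LOW,KLOSW}, follows a repetition through its mismatches. The number of mismatches may grow with the number of periods, as long as it does not depend on the scale. For example, a coding of a rotation by intervals differs from a suitable shift of itself in boundedly many places per period, and so has infinite $\mathbf{Rdio}$ \cite[Section~7]{Nguyen2}.

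Linear complexity alone does not give this property, since the Thue--Morse word has finite $\mathbf{Rdio}$ \cite[Section~6]{Nguyen2}. We observe that it does once the shift is replaced by a rule predicting each letter from the preceding ones. If $p(n)\leq Cn$, then $\xi$ is a combination of boundedly many sparse series in $1/b$, which record the mismatches.

These series describe arbitrarily many windows, and this allows us to dispense with the Subspace Theorem. We pass to a limit in which $b^n$ behaves like a variable, as in the work of Robinson and Roquette \cite{RR}, and we differentiate the equation $P(\xi)=0$. The differentiation is justified by a Pad\'e-type construction in the spirit of the methods of Runge and Mahler; see \cite{AF} for Mahler's method and automatic numbers. The last step resembles B\'ezivin's theorem \cite{Bezivin} on solutions of linear differential equations whose Taylor coefficients lie in a finitely generated group.

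\subsection{Exponential moments}
The expansion of $\xi$ has $\mathbf{Rdio}$ equal to $1$ \cite[Section~2]{Nguyen2}, and Theorem~\ref{theorem: log} comes from a quantitative form of the corresponding fact for exact repetitions. To exclude repetitions of relative length $1/C$, the Roth--Schmidt method ordinarily uses about $C^2$ scales, because its auxiliary polynomial comes from the law of large numbers; see \cite{EF}. In our situation, the denominator of a monomial and its real size are governed by nearly the same random variable. Comparing two exponential moments shows that about $C$ scales suffice. For the non-vanishing step, we use Evertse's version of Roth's lemma \cite{Evertse}.

\subsection*{Organization}
Section~\ref{section: preliminaries} collects the tools. Section~\ref{section: mismatches} turns low complexity into sparse mismatches, and Section~\ref{section: effective} proves Theorem~\ref{theorem: effective}. Section~\ref{section: repetitions}, which is independent of these two sections, proves Theorems~\ref{theorem: log} and~\ref{theorem: changes}. Section~\ref{section: final} lists some questions.

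\section{Preliminaries}\label{section: preliminaries}

We write $\mathbf a[r,s]=a_r\cdots a_s$. Every subword of $\mathbf a$ extends to the right, so $p$ is non-decreasing.

\subsection{Sums of boundedly many powers}

\begin{proposition}\label{proposition: quotients}
Let $\beta\geq2$ and $w\geq1$ be integers, and let $\mathcal A\subset\R$ be finite. Let $\mathcal R$ be the set of sums of at most $w$ numbers $\alpha\beta^j$ with $\alpha\in\mathcal A$ and $j\in\Z$. Then there is a non-empty open interval $I\subset[1,\beta]$ such that no quotient of two elements of $\mathcal R$ lies in $\bigcup_{j\in\Z}\beta^jI$.
\end{proposition}

\begin{proof}
We first show that $\mathcal R$ is closed. It contains $0$, so let $x_\nu\in\mathcal R$ tend to $x\neq0$. Along a subsequence, the coefficients are fixed, and each difference of two exponents is constant or tends to $\pm\infty$. Group the terms whose exponents have constant differences, and discard the groups with sum zero. The remaining group with the largest exponents has sum $\gamma\beta^{j_\nu}\in\mathcal R$ with $\gamma\neq0$ fixed, and $x_\nu\sim\gamma\beta^{j_\nu}$. Hence $j_\nu$ is eventually constant and $x\in\mathcal R$.

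The set $\mathcal R$ is invariant under multiplication by $\beta^{\pm1}$, and $\mathcal R_1=\{x\in\mathcal R:1\leq|x|\leq\beta\}$ is compact and countable. The quotients lying in $[1,\beta]$ belong to the compact countable set $\bigcup_{j=-1}^2\beta^j\mathcal R_1/\mathcal R_1$, so they avoid an interval $I$. By invariance, the quotients avoid every $\beta^jI$.
\end{proof}

\subsection{Auxiliary polynomials}
We use Siegel's lemma in the following form: fewer than $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients bounded by $A\geq1$, have a non-zero integer solution bounded by $UA$.

For a non-zero polynomial $F$ over $\Q$, let $H_2(F)$ be the Euclidean norm of its coefficient vector, scaled to have coprime integer entries. For a hyperplane $V$ of $\Q^{g+1}$, let $H_2(V)$ be the height of a linear form defining it. The next result is \cite[Lemma~26]{Evertse}; see also \cite[Proposition~12.1]{EF}.

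\begin{proposition}\label{proposition: Roth}
Let $m\geq2$, $g\geq1$ and $0<\varepsilon\leq1$. Let $D_1,\ldots,D_m$ be positive integers with $D_h/D_{h+1}\geq2m^2/\varepsilon$. Let $F\neq0$ be a polynomial over $\Q$ which is homogeneous of degree $D_h$ in the block $(X_{h,0},\ldots,X_{h,g})$ for $1\leq h\leq m$. Let $V_1,\ldots,V_m$ be hyperplanes of $\Q^{g+1}$, each with a given basis, such that
\[H_2(V_h)^{D_h}\geq\left(e^{D_1+\cdots+D_m}H_2(F)\right)^{g(3m^2/\varepsilon)^m}.\]
Then there are a multi-index $\mathbf i=(i_{h,l})$ with $\sum_{h,l}i_{h,l}/D_h\leq2m\varepsilon$, and points $\mathbf x_h\in V_h$ whose coordinates in the given bases are integers bounded by $(g+1)/\varepsilon$, such that
\[F_{\mathbf i}(\mathbf x_1,\ldots,\mathbf x_m)\neq0,\qquad\text{where }F_{\mathbf i}=\frac{1}{\mathbf i!}\,\frac{\partial^{\mathbf i}F}{\partial X^{\mathbf i}}.\]
\end{proposition}

\section{Low complexity and sparse mismatches}\label{section: mismatches}

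\begin{definition}\label{definition: sparse}
Let $k,\ell\geq1$ be integers. A \emph{$(k,\ell)$-sparse expansion} of $\xi$ consists of
\begin{itemize}
\item[(i)] rational numbers $w_i=x_i/y_i$ with $|x_i|\leq b^{k\ell}$ and $1\leq y_i\leq b^{k\ell}$, for $1\leq i\leq k$;
\item[(ii)] integers $\epsilon_{i,t}\in\{0,1\}$ and $s_{i,t}$ with $t\ell\leq s_{i,t}<(t+1)\ell$, for $t\geq0$,
\end{itemize}
such that, for every $T\geq1$, the number
\begin{equation}\label{eq: xiT}
\xi_T=\sum_{i=1}^kw_i\sum_{t=0}^{T-1}\epsilon_{i,t}b^{-s_{i,t}}
\end{equation}
lies in $[0,1]$ and satisfies $|\xi-\xi_T|\leq b^{-T\ell}$.
\end{definition}

Here $i$ is the type of a mismatch, and each type occurs at most once in each window $[t\ell,(t+1)\ell)$.

\begin{proposition}\label{proposition: sparse}
Let $C,n\geq1$ be integers with $p(n)\leq Cn$. Then $\xi$ has a $(15C,\ell)$-sparse expansion with $\ell\geq n/15$.
\end{proposition}

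\begin{proof}
If $n<15$, then at most $15C$ digits occur. We take $\ell=1$ and $s_{i,t}=t$, and the $w_i$ are the occurring digits divided by $b$. Here and below, unused data are filled in with $w_i=0$ or $\epsilon_{i,t}=0$.

Let $n\geq15$. There is an integer $m$ with $\lfloor n/2\rfloor\leq m<n$ and $p(m+1)-p(m)\leq2C$. We set $\ell=\lfloor m/2\rfloor\geq n/5$. For each subword $U$ of length $m$, choose a letter $\pi(U)$ such that $U\pi(U)$ is a subword, and choose it so that $U\pi(U)$ has a period at most $m/2$ whenever this is possible. A subword $Ua$ with $a\neq\pi(U)$ is called a \emph{mismatch}. There are $p(m+1)-p(m)\leq2C$ such words.

\begin{claim}\label{claim: separated}
Two occurrences of the same mismatch start more than $m/2$ apart.
\end{claim}
\begin{proof}[Proof of the claim]
Otherwise the mismatch $Ua$ has a period $e\leq m/2$. By our choice, $U\pi(U)$ then has a period $e'\leq m/2$. Writing $U=u_1\cdots u_m$, we get
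\[a=u_{m+1-e}=u_{m+1-e-e'}=u_{m+1-e'}=\pi(U),\]
a contradiction.
\end{proof}

Extend $U$ to an infinite word by repeatedly applying $\pi$ to the last $m$ letters, and let $\rho(U)\in[0,1]$ be the number with these digits. Two of the first $p(m)+1$ subwords of length $m$ of this word coincide, so $\rho(U)$ is rational with denominator at most $b^{Cn}$. For $s\geq0$, put $U_s=\mathbf a[s+1,s+m]$ and
\[\theta_s=\sum_{j=1}^sa_jb^{-j}+b^{-s}\rho(U_s)\in[0,1].\]
Then $|\xi-\theta_s|\leq b^{-s}$, and
\[\theta_{s+1}-\theta_s=b^{-s}\left(\frac{a_{s+1}+\rho(U_{s+1})}{b}-\rho(U_s)\right).\]
The bracket depends only on $\mathbf a[s+1,s+m+1]$, and it vanishes unless this word is a mismatch. It has absolute value at most $1$ and denominator at most $b^{2Cn+1}\leq b^{15C\ell}$.

We take for the $w_i$ the brackets attached to the mismatches, together with $\rho(U_0)$, which is used once, at position $0$. By Claim~\ref{claim: separated}, each mismatch occurs for at most one $s$ in each window. This gives a sparse expansion with $\xi_T=\theta_{T\ell}$.
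\end{proof}

\section{The effective lower bound}\label{section: effective}

We fix $d\geq2$ and $k\geq1$, and we describe by first-order axioms a sparse expansion in which $b^\ell$ is infinitely large. The language is that of ordered rings, with a function $s\mapsto b^s$ and constants $\ell,c_0,\ldots,c_d,x_i,y_i,\epsilon_{i,t},s_{i,t}$, where $1\leq i\leq k$ and $t\in\N$. We put $b=b^1$, $P=\sum_jc_jX^j$ and $w_i=x_i/y_i$, and we define $\xi_T$ by \eqref{eq: xiT}. Inequalities between fractions are read after clearing denominators. The theory $\Sigma(d,k)$ has the following axioms.
\begin{itemize}
\item[(A1)] The structure is a totally ordered integral domain with no element strictly between $0$ and $1$. We have $\ell\geq1$ and $b\geq2$. For $s,s'\geq0$, we have $b^s\geq1$ and $b^{s+s'}=b^sb^{s'}$.
\item[(A2)] Both $c_d$ and the discriminant of $P$ are non-zero, and $y^dP(x/y)\neq0$ for all $x$ and all $y\neq0$.
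\item[(A3)] The conditions in (i) and (ii) of Definition~\ref{definition: sparse} hold.
\item[(B$_T$)] We have $(2|c_j|)^T\leq b^\ell$ for all $j$, and $|P(\xi_T)|\leq b^{-(T-1)\ell}$.
\end{itemize}
There is one axiom (B$_T$) for each integer $T\geq1$.

\begin{theorem}\label{theorem: no model}
The theory $\Sigma(d,k)$ has no model.
\end{theorem}

\begin{proof}
Assume that $Z$ is a model. It contains $\Z$, and each positive element of $Z\setminus\Z$ exceeds every integer.

\smallskip
\textbf{Step 1}: a valued field. Let $Z_1$ be the ring of all $x\in Z$ such that $|x|\leq b^{j\ell}$ for some $j\in\N$, and let $K$ be its fraction field. For $x\in K^\times$, put
\[v(x)=\sup\{i/j:\ i,j\in\Z,\ j\geq1,\ |x|^j\leq b^{-i\ell}\}.\]
This is a homomorphism $K^\times\to\R$, non-increasing in $|x|$, with $v(b^{-\ell})=1$. The axioms (B$_T$) give $v(2)=0$. Thus $v$ is a non-archimedean valuation which is trivial on $\Q$. By (A1),
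\begin{equation}\label{eq: Liouville}
v(x)\leq0\quad\text{for all }x\in Z_1\setminus\{0\}.
\end{equation}
We have $t\leq v(b^{-s_{i,t}})\leq t+1$, so in the completion $\widehat K$ we can form
\[f_i=\sum_{t\geq0}\epsilon_{i,t}b^{-s_{i,t}},\qquad\zeta=\sum_{i=1}^kw_if_i.\]
By (B$_T$), we have $P(\zeta)=0$. We will show that $\zeta\in K$, which contradicts (A2).

\smallskip
\textbf{Step 2}: derivations. Let $\mathcal M\subset K^\times$ be the group of \emph{monomials} $b^{-s}$, where $|s|\leq j\ell$ for some $j\in\N$. Let $K_0$ be the fraction field of the ring $\{x\in Z_1:v(x)\geq0\}$. By \eqref{eq: Liouville}, $v$ is trivial on $K_0$. This field contains the $c_j$ and every monomial of valuation $0$. Two monomials with the same valuation $\mu$ therefore span the same $K_0$-line, whose non-zero elements all have valuation $\mu$. Hence the subring $K_0[\mathcal M]$ of $K$ is the direct sum of these lines. We regard it as graded by the \emph{degree} $\mu\in\R$.

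Setting $\partial x=\mu\otimes x$ for $x$ of degree $\mu$ defines a derivation from $K_0[\mathcal M]$ to the $K$-vector space $\R\otimes_\Q K$. As the characteristic is zero, it extends to a derivation
\[\partial\colon K\to\R\otimes_\Q K,\]
and we fix one extension. For each $\Q$-linear map $\phi\colon\R\to\Q$, the map $\partial_\phi=(\phi\otimes\mathrm{id})\circ\partial$ is a derivation of $K$ which kills the $c_j$.

Let $A=\Q[\mathcal M]$, a graded subring, and let $L$ be its fraction field. Each $\partial_\phi$ preserves $A$ and $L$, and $v(\partial_\phi x)\geq v(x)$ on $L$. Thus $\partial_\phi|_L$ extends by continuity to a derivation $\widehat\partial_\phi$ of the closure of $L$ in $\widehat K$. No continuity is asserted for $\partial_\phi$ on $K$.

Let $B\subset A$ be the $\Q$-algebra generated by the $b^{-s_{i,t}}$ with $t\geq1$. Let $\widehat B$ be its closure, and let $S$ be the $L$-linear span of $\widehat B$. Then $S$ is a ring which contains the $f_i$ and is stable under each $\widehat\partial_\phi$.

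\begin{claim}\label{claim: disjoint}
The multiplication map $K\otimes_LS\to\widehat K$ is injective.
\end{claim}
\begin{proof}[Proof of the claim]
For $D\geq0$, let $B_{\leq D}$ be the part of $B$ of degree at most $D$, and put $h(D)=\dim_\Q B_{\leq D}\geq1$. Counting monomials in the generators gives
\begin{equation}\label{eq: partitions}
h(D)\leq e^{\eta D}\prod_{t\geq1}(1-e^{-\eta t})^{-k}\quad\text{for every }\eta>0.
\end{equation}
In particular, $h(D)$ is finite, and each element of $\widehat B$ is uniquely a convergent sum of homogeneous elements of $B$.

Suppose that $\sum_{j=1}^r\omega_jG_j=0$, where $G_j\in\widehat B$ and the $\omega_j\in K$ are not all zero. It suffices to show that the $G_j$ are linearly dependent over $L$. We may assume that $\omega_j\in Z_1$. The vectors $R\in L^r$ with $\sum\omega_jR_j=0$ form a proper subspace, so they are all killed by a non-zero linear form $\Lambda$ with coefficients in $L$.

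Let $J>-\min_jv(\omega_j)\geq0$. By \eqref{eq: partitions}, $h$ does not grow exponentially, so there is $D\geq0$ with
\[r\,\bigl(h(D+J)-h(D)\bigr)<h(D).\]
By linear algebra, there is a non-zero $Q\in B_{\leq D}$ such that no $QG_j$ has a component of degree in $(D,D+J]$. Write
\[QG_j=R_j+E_j,\qquad R_j\in B_{\leq D},\quad v(E_j)>D+J.\]
The element $x=\sum\omega_jR_j=-\sum\omega_jE_j$ satisfies $v(x)>D$. On the other hand, the $R_j$ have a common denominator $\nu b^{s}$, where $\nu$ is a positive integer and $v(b^{-s})\leq D$. Then $\nu b^sx$ lies in $Z_1$ and has positive valuation. By \eqref{eq: Liouville}, $x=0$.

It follows that $\Lambda(R_1/Q,\ldots,R_r/Q)=0$. Since $v(Q)\leq D$, we also have $v(G_j-R_j/Q)>J$. Letting $J\to\infty$, we obtain $\Lambda(G_1,\ldots,G_r)=0$.
\end{proof}

\textbf{Step 3}: a differential system. The derivations $\partial_\phi$ of $K$ and $\widehat\partial_\phi$ of $S$ agree on $L$, so they define a derivation of $K\otimes_LS$. By Claim~\ref{claim: disjoint}, this ring is a subring of $\widehat K$ containing $\zeta$. We have $P(\zeta)=0$, and $P'(\zeta)\neq0$ by (A2). Hence the derivation kills $\zeta$.

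Choose a basis $\omega_1,\ldots,\omega_r$ of the $L$-span of the $w_i$, scaled so that each $w_i$ lies in $\sum_jA\omega_j$. Then $\zeta=\sum_j\omega_jg_j$ with $g_j\in\sum_iAf_i$, and
\[\sum_j\partial_\phi\omega_j\otimes g_j+\sum_j\omega_j\otimes\widehat\partial_\phi g_j=0\quad\text{in }K\otimes_LS.\]
Choose $L$-linear maps $\pi_i\colon K\to L$ with $\pi_i(\omega_i)=1$ and $\pi_i(\omega_j)=0$ for $j\neq i$. Applying $\pi_i\otimes\mathrm{id}$ gives
\[\widehat\partial_\phi g_i=-\sum_j\pi_i(\partial_\phi\omega_j)\,g_j.\]
The finitely many elements $(\mathrm{id}\otimes\pi_i)(\partial\omega_j)$ of $\R\otimes_\Q L$ have a common denominator $\delta\in A\setminus\{0\}$. Put $\mathbf g=(g_1,\ldots,g_r)$ and $\mathbf y=\delta\mathbf g$. We obtain a matrix $M$ over $\R\otimes_\Q A$, independent of $\phi$, such that
\begin{equation}\label{eq: system}
\widehat\partial_\phi\mathbf y=M_\phi\,\mathbf g,\qquad\text{and hence}\qquad\delta\,\widehat\partial_\phi\mathbf y=M_\phi\,\mathbf y,
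\end{equation}
for all $\phi$, where $M_\phi=(\phi\otimes\mathrm{id})(M)$.

Write $\mathbf y=\sum_\mu\mathbf y_\mu$, with $\mathbf y_\mu\in A^r$ homogeneous of degree $\mu$. Only finitely many degrees occur below any given bound.

\begin{claim}\label{claim: gaps}
There are an integer $\beta\geq2$ and a non-empty open interval $I\subset[1,\beta]$ such that $\mathbf y_\mu=0$ for all $\mu\in\bigcup_j\beta^jI$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $\beta=b$ if $b\in\N$, and $\beta=2$ otherwise. For $s>0$ in $Z$, either $b,s\in\N$ or $b^s$ exceeds every integer. Thus the ratio of two monomials is either a power of $\beta$, or infinitely large, or infinitely small. Choose one monomial in each class of monomials with rational ratios. The chosen monomials form a $\Q$-basis of $A$, since in a linear relation the largest one could not cancel. They also form an $\R$-basis of $\R\otimes_\Q A$.

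Taking the part of degree $\mu$ in the first equation of \eqref{eq: system}, for all $\phi$, yields
\begin{equation}\label{eq: degree}
\mu\otimes\mathbf y_\mu=(M\mathbf g)_\mu.
\end{equation}
Each entry of $\mathbf y$ or of $M\mathbf g$ is a fixed finite sum of terms $\alpha\,b^{-s}f_i$ with $\alpha\in\R$. Each $f_i$ has at most two monomials of any given degree, and they have coefficient $1$. Therefore, in the basis above, all coordinates of $\mathbf y_\mu$ and of $(M\mathbf g)_\mu$ lie in a set $\mathcal R$ as in Proposition~\ref{proposition: quotients}, independent of $\mu$. If $\mathbf y_\mu\neq0$, then \eqref{eq: degree} shows that $\mu$ is a quotient of two elements of $\mathcal R$. The claim follows from that proposition.
\end{proof}

\textbf{Step 4}: conclusion. Choose $J$ such that all degrees occurring in $\delta$ and $M$ lie in $[-J,J]$. The gaps $\beta^jI$ of length greater than $2J$ cut $\mathbf y$ into pieces lying in $A^r$. The images of two different pieces under $\delta\partial_\phi-M_\phi$ have no degree in common. By \eqref{eq: system}, each piece is therefore killed by all these operators.

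Suppose that more than $r$ pieces are non-zero. Take a shortest non-trivial relation $\sum_jz_j\mathbf y^{(j)}=0$ between non-zero pieces, with $z_j\in L^\times$ and one $z_j$ equal to $1$. Applying $\delta\partial_\phi-M_\phi$ gives the shorter relation $\sum_j(\partial_\phi z_j)\mathbf y^{(j)}=0$. Hence $\partial_\phi z_j=0$ for all $j$ and $\phi$.

Write $z_j=x/x'$ with $x,x'\in A$. The components of degree $v(x)+v(x')$ in $x'\partial_\phi x=x\partial_\phi x'$ give $\phi(v(x))=\phi(v(x'))$ for all $\phi$, so $v(z_j)=0$. The pieces have distinct valuations, the valuation of a vector being the minimum over its entries. Thus the term of least valuation in the relation cannot cancel, which is a contradiction.

So there are finitely many non-zero pieces, and $\mathbf y\in A^r$. It follows that $\mathbf g\in L^r$ and $\zeta\in K$, contrary to (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: effective}]
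Let $k=15C$. The axioms of $\Sigma(d,k)$ can be listed by an algorithm, given $d$ and $k$. By Theorem~\ref{theorem: no model} and G\"odel's completeness theorem, a contradiction can be derived from them. We enumerate formal derivations until one is found. Let $T_0\geq2d$ be an integer such that this derivation uses (B$_T$) only for $T\leq T_0$, and set $N=15T_0$.

Assume that $b^n\geq(2H)^N$ and $p(n)\leq Cn$. Proposition~\ref{proposition: sparse} gives a $(k,\ell)$-sparse expansion with $b^\ell\geq(2H)^{T_0}\geq d^2H$. We interpret the language in $\Z$, using this expansion and the minimal polynomial of $\xi$. Then (A1)--(A3) hold. Since $|P'|\leq d^2H$ on $[0,1]$, we have
\[|P(\xi_T)|\leq d^2Hb^{-T\ell}\leq b^{-(T-1)\ell}.\]
Thus (B$_T$) holds for all $T\leq T_0$, contrary to the choice of $T_0$.
\end{proof}

\section{Repetitions at many scales}\label{section: repetitions}

\begin{definition}
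Let $C\geq2$. An integer $n\geq1$ is \emph{$C$-repetitive} if there are integers $r\geq0$, $s$ and $z$ such that
\[r+n\leq s\leq Cn\quad\text{and}\quad|(b^s-b^r)\xi-z|\leq b^{-n}.\]
\end{definition}

\begin{theorem}\label{theorem: chain}
Let $C\geq2$, and put
\[m=\lceil5000\,C\log(2d)\rceil,\quad\omega=400Cm^2,\quad n_0=16dm(600Cm^2)^m\log(100H).\]
There are no $C$-repetitive integers $n_1,\ldots,n_{2m}$ with $n_1\geq n_0$ and $n_{h+1}\geq\omega n_h$ for all $h$.
\end{theorem}

\begin{proof}
We first attach to each repetition a hyperplane spanned by good approximations.

\begin{claim}\label{claim: hyperplane}
Let $n\geq n_0$ be $C$-repetitive. Then there are $g\in\{1,2\}$, integers $e_1,\ldots,e_g\in[0,Cn]$, a real number $\alpha\in[n/4,n/2]$, and a hyperplane $V\subset\Q^{g+1}$ with $\log H_2(V)\geq n/(8d)$, which has a basis of vectors $(x_0,\ldots,x_g)$ satisfying
\begin{equation}\label{eq: basis}
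x_0\in\Z,\quad b^{e_l}x_l\in\Z,\quad|x_0|\leq b^\alpha,\quad|x_l-\xi x_0|\leq2b^{-e_l-2\alpha/g}
\end{equation}
for $1\leq l\leq g$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $p_j/q_j$ be the continued fraction convergents of $b^r\xi$, so that $|q_jb^r\xi-p_j|<1/q_{j+1}$. Choose $j$ with $q_j\leq b^{n/4}<q_{j+1}$.

\textbf{Case 1}: $q_{j+1}>b^{n/2}$. We take $g=1$, $e_1=r$, $\alpha=n/4$ and the vector $(q_j,p_j/b^r)$, which satisfies \eqref{eq: basis}. The rational number $\theta=p_j/(q_jb^r)$ has denominator at most $H_2(V)$, and $|\xi-\theta|\leq b^{-n/2}$. Hence
\[H_2(V)^{-d}\leq|P(\theta)|\leq d^22^dHb^{-n/2}.\]
Since $n_0\geq5\log(d^22^dH)$, we get $\log H_2(V)\geq n/(8d)$.

\textbf{Case 2}: $q_{j+1}\leq b^{n/2}$. We take $g=2$, $e_1=r$, $e_2=s$ and $b^\alpha=q_{j+1}$. The two vectors
\[\left(q_i,\ \frac{p_i}{b^r},\ \frac{p_i+q_iz}{b^s}\right),\qquad i\in\{j,j+1\},\]
are independent. They satisfy \eqref{eq: basis}, because $|q_ib^s\xi-p_i-q_iz|\leq b^{-\alpha}+b^{\alpha-n}\leq2b^{-\alpha}$. They span the plane $zX_0+b^rX_1-b^sX_2=0$, whose height is at least $b^{s-r}\geq b^n$.
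\end{proof}

Assume that $n_1,\ldots,n_{2m}$ exist. We keep $m$ of them with the same $g$, renumber them $n_1<\cdots<n_m$, and denote their data by $e_{h,l}$, $\alpha_h$ and $V_h$. Let $\Delta$ be a positive common multiple of the $n_h$, and put
\[D_h=\Delta/n_h,\qquad D=D_1+\cdots+D_m\leq m\Delta/n_0.\]
For a multi-index $\mathbf j=(j_{h,l})$, where $1\leq h\leq m$ and $0\leq l\leq g$, set
\[S_h=\sum_{l\geq1}e_{h,l}\,j_{h,l},\qquad R_h=\alpha_h\Bigl(\frac2g\sum_{l\geq1}j_{h,l}-j_{h,0}\Bigr),\]
and let $S=\sum_hS_h$ and $R=\sum_hR_h$. Let $\mathcal J$ be the set of $\mathbf j$ with $\sum_lj_{h,l}=D_h$ for all $h$. Note that $|\mathcal J|\leq3^D$.

\begin{claim}\label{claim: moments}
There is $t\in\R$ such that
\[|\{\mathbf j\in\mathcal J:S\leq t\}|>2d\,|\{\mathbf j\in\mathcal J:S+R\leq t+m\Delta/24\}|.\]
\end{claim}
\begin{proof}[Proof of the claim]
We give $\mathcal J$ the uniform probability, and we put $\kappa=1/96$ and $\tau=\kappa/(C\Delta)$. If the claim fails for all $t$, then integration against $\tau e^{-\tau t}\,dt$ gives
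\begin{equation}\label{eq: moments}
\E[e^{-\tau S}]\leq2d\,e^{\kappa m/(24C)}\,\E[e^{-\tau(S+R)}].
\end{equation}
The $m$ blocks are independent. Fix $h$, and write $u=\tau S_h$ and $y=\tau R_h$. Then $0\leq u\leq\kappa$ and $|y|\leq\kappa/C$. By symmetry, $\E[j_{h,l}]=D_h/(g+1)$, so
\[\E[y]=\frac{\tau\alpha_hD_h}{g+1}\geq\frac{\kappa}{12C}.\]
Moreover,
\[e^{-u}(e^{-y}-1)\leq e^{-u}(y^2-y)\leq-y+u|y|+y^2\leq-y+2\kappa^2/C.\]
It follows that $\E[e^{-u-y}]\leq\E[e^{-u}]-\kappa/(16C)\leq e^{-\kappa/(16C)}\E[e^{-u}]$. Multiplying over $h$ and using \eqref{eq: moments}, we obtain $1\leq2d\,e^{-m/(4608C)}$. This contradicts the choice of $m$.
\end{proof}

We now construct the auxiliary polynomial. Introduce the variables $Y_{h,0}=X_{h,0}$ and $Y_{h,l}=X_{h,l}-\xi X_{h,0}$ for $l\geq1$. We seek an integer combination $F\neq0$ of the monomials $X^{\mathbf j}$ with $\mathbf j\in\mathcal J$ and $S\leq t$, whose expansion in the variables $Y$ has no monomial with $S+R\leq t+m\Delta/24$.

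Each coefficient of $X^{\mathbf j}$ in the variables $Y$ is an integer bounded by $2^D$ times a power $\xi^\nu$ with $\nu\leq D$. If $c_d$ is the leading coefficient of $P$, then $c_d^D\xi^\nu$ has integer coordinates bounded by $(2H)^D$ in the basis $1,\xi,\ldots,\xi^{d-1}$. Thus each condition amounts to $d$ equations with integer coefficients bounded by $(4H)^D$. By Claim~\ref{claim: moments} and Siegel's lemma, there is a solution $F$ with coefficients bounded by $(12H)^D$. The sum of their absolute values is at most $(36H)^D$.

We apply Proposition~\ref{proposition: Roth} with $\varepsilon=1/(200C)$. Its hypotheses hold, since $D_h/D_{h+1}\geq\omega=2m^2/\varepsilon$ and
\[g(3m^2/\varepsilon)^m\log\bigl(e^DH_2(F)\bigr)\leq2(600Cm^2)^mD\log(100H)\leq\frac{\Delta}{8d}\leq D_h\log H_2(V_h).\]
Let $\Phi=F_{\mathbf i}(\mathbf x_1,\ldots,\mathbf x_m)\neq0$ be the resulting value. The polynomial $F_{\mathbf i}$ has integer coefficients, and its monomials in the variables $X$ still satisfy $S\leq t$. By \eqref{eq: basis},
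\begin{equation}\label{eq: lower}
|\Phi|\geq b^{-t}.
\end{equation}

For an upper bound, we use the variables $Y$. One differentiation in block $h$ lowers $S+R$ by at most $(C+1)n_h\leq2C\Delta/D_h$. The total loss is at most $4Cm\varepsilon\Delta=m\Delta/50$, so every monomial of $F_{\mathbf i}$ satisfies $S+R\geq t+m\Delta/50$. The absolute values of its coefficients in these variables have sum at most $4^D(36H)^D$. At $\mathbf x_h$, \eqref{eq: basis} gives
\[|Y_{h,0}|\leq2400C\,b^{\alpha_h},\qquad|Y_{h,l}|\leq2400C\,b^{-e_{h,l}-2\alpha_h/g}\quad(l\geq1).\]
Therefore
\[|\Phi|\leq(345600\,CH)^D\,b^{-t-m\Delta/50}<b^{-t},\]
because $D\leq m\Delta/n_0$ and $n_0>50\log_2(345600\,CH)$. This contradicts \eqref{eq: lower}.
\end{proof}

Let $\mathcal E(C)$ be the set of $\ell\geq1$ such that $\mathbf a[r+1,r+\ell]=\mathbf a[s+1,s+\ell]$ for some $0\leq r<s\leq C\ell$.

\begin{corollary}\label{corollary: harmonic}
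There is an effectively computable $c=c(d,H)\geq1$ such that $\sum_{\ell\in\mathcal E(C)}1/\ell\leq c\,C\log C$ for all $C\geq2$.
\end{corollary}

\begin{proof}
Let $\ell\in\mathcal E(C)$ with $\ell\geq2$, and put $n=\lfloor\ell/2\rfloor$. The word $\mathbf a[r+1,s+\ell]$ has period $s-r$. Let $s'-r$ be the least multiple of $s-r$ which is at least $n$. Then $s'<s+n\leq4Cn$ and $s'+n\leq s+\ell$. Hence the fractional parts of $b^r\xi$ and $b^{s'}\xi$ share their first $n$ digits, and $n$ is $4C$-repetitive.

We apply Theorem~\ref{theorem: chain} with $4C$ in place of $C$. A greedy choice covers the $4C$-repetitive integers $n\geq n_0$ by fewer than $2m$ intervals $[x,\omega x)$. Each $n$ comes from at most two values $\ell\geq2n$. Thus
\[\sum_{\ell\in\mathcal E(C)}\frac1\ell\leq2+\log n_0+2m(1+\log\omega)\ll_{d,H}C\log C.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: log}]
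If $p(n)\leq Cn$, then two of the first $p(n)+1$ subwords of length $n$ coincide, so $n\in\mathcal E(C)$. Corollary~\ref{corollary: harmonic} gives the first assertion.

For large $X$, put $C_X=\log X/(10c\log\log X)$. Then
\begin{equation}\label{eq: CX}
\sum_{\ell\in\mathcal E(C_X)}\frac1\ell\leq\frac{\log X}{10}.
\end{equation}
Hence some $n\in[\sqrt X,X]$ satisfies $p(n)>C_Xn\geq n\log n/(10c\log\log n)$. Finally, taking $C=(\log X)^\eta$ shows that the sum of $1/n$ over the $n\leq X$ with $p(n)\leq n(\log n)^\eta$ is $o(\log X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: changes}]
Let $X$ be large and $C=C_X$. Assume that there are at most $C(\log X)/100$ digit changes before position $X$. The interval $[\sqrt X,X]$ contains at least $(\log X)/2$ intervals $(2^i,2^{i+1}]$, and at least $(\log X)/4$ of them contain at most $C/25$ changes.

Each of the latter contains a run of at least $20\cdot2^i/C$ equal digits. Consequently, every integer in $(2^{i+1}/C,2^{i+2}/C]$ belongs to $\mathcal E(C)$. These ranges are disjoint, and each contributes at least $1/2$ to the sum in \eqref{eq: CX}. That sum is then at least $(\log X)/8$, a contradiction.
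\end{proof}

\section{Final remarks}\label{section: final}

Theorem~\ref{theorem: effective} covers every large $n$, but its rate is only computable. Theorem~\ref{theorem: log} has an explicit rate, but it allows exceptions.

\begin{question}
Is there $\eta>0$ such that $p(n)\geq n(\log n)^\eta$ for all large $n$?
\end{question}

For $n=1$, the argument of Section~\ref{section: effective} involves only power series in the single variable $1/b$. This seems the natural case in which to look for an explicit value of $N$.

\begin{question}
How fast does the number of distinct digits of $\xi$ in base $b$ grow with $b$?
\end{question}

The proof of Theorem~\ref{theorem: chain} needs about $C$ scales, with consecutive ratios polynomial in $C$. It therefore stops at $C\asymp\log n/\log\log n$.

\begin{question}
Is $p(n)/(n\log n)$ unbounded?
\end{question}

\end{document}
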